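\documentclass[10pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
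\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\ps}[1]{\bC\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Non-amenable division rings need not contain free algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct a division ring $D$ of characteristic zero, generated as a ring by two elements and transcendental over its center, in which every subring is either locally PI or a division ring. We also prove that every finite subset generating a non-PI subring satisfies a linear isoperimetric inequality. Thus $D$ is non-amenable and has exponential growth, but it has no non-commutative free subalgebra. This gives a negative answer to the von Neumann problem for division rings and to a question of Anick on growth. It also follows that $D$ has no proper order and no non-trivial valuation. The ring is a limit of division algebras over number fields. We obtain it by imposing algebraic relations of large degree, while keeping the representation schemes smooth and controlling their $p$-adic points.
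\end{abstract}

\tableofcontents

\section{Introduction}

Free subalgebras and amenability are two standard ways of measuring the size of a division ring. They arise in the study of Ore localization \cite{Jat}, of quotient rings of Weyl algebras and Ore extensions \cite{ML83, BR}, and of group algebras \cite{Bar08, Bar19}. An algebra $A$ over a field $Z$ is \emph{amenable} if, for every finite set $S \subset A$ and every $\varepsilon>0$, some finite-dimensional subspace $U \subset A$ satisfies
$$
\dim_Z (U + SU) < (1+\varepsilon) \dim_Z U .
$$

Elek studied this condition for division rings in \cite{Elek}. He showed that division rings of finite Gelfand--Kirillov transcendence degree are amenable, and that the free skew field is not. For groups, the von Neumann problem asks whether non-amenability is always caused by a free subgroup, and Olshanskii showed that it is not \cite{Ols}. The corresponding problem here is the following:

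\begin{prob} \label{prob:vn}
Let $D$ be a division ring which is not amenable over its center. Must $D$ contain a non-commutative free subalgebra?
\end{prob}

We answer this in the negative, by a construction which constrains all subrings at once. Subrings are not required to contain $1$. A ring is \emph{locally PI} if each of its finitely generated subrings satisfies a polynomial identity.

\begin{thm} \label{thm:main}
There is a division ring $D$ of characteristic zero, whose center $Z$ is algebraic over $\bQ$, with the following properties.
\begin{enumerate}
\item $D$ is generated as a ring by two elements $x,y$, and $x$ is transcendental over $Z$. In particular, $D$ is not PI.
\item Every subring of $D$ is either locally PI or a division ring.
\item If a finite set $S \subset D$ generates a subring which is not PI, then there is $\delta>0$ such that
$$
\dim_Z(U+SU) \geq (1+\delta) \dim_Z U
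$$
for all finite-dimensional $Z$-subspaces $U \subset D$.
\end{enumerate}
\end{thm}

The theorem is the combination of Propositions \ref{prop:alternative}, \ref{prop:center}, and \ref{prop:expansion}. A free ring on two generators is neither locally PI nor a division ring. So $D$ has no non-commutative free subalgebra, while it is non-amenable by (3). We discuss the result from three points of view before turning to the method.

\medskip
\noindent\textbf{(I) Asymptotic algebra: The von Neumann problem}\\
Counterexamples for groups do not carry over to Problem \ref{prob:vn} through their group algebras. By Bartholdi and Kielak \cite{Bar08, Bar19}, a non-amenable group algebra without zero divisors is not an Ore domain, and so it contains a free subalgebra by \cite{Jat}. Free subalgebras are in fact hard to avoid: Makar-Limanov found one in the quotient ring of the Weyl algebra \cite{ML83}, which is amenable. In our example every subring is an Ore domain, yet a $Z$-subalgebra is amenable only if it is locally PI (Corollary \ref{cor:amenable}).

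\medskip
\noindent\textbf{(II) Division algebras: Free subalgebras and growth}\\
The free subalgebra conjecture of Makar-Limanov and Stafford predicted that a division ring is either locally PI or contains a free subalgebra, see \cite{BR}. Smoktunowicz \cite{Smo} records a question of Anick, asking whether a free subalgebra exists at least in every division algebra of exponential growth. Theorem \ref{thm:main} shows that it need not.

The closest earlier result known to us is the recent negative solution of the Kurosh problem in \cite{OAI}: a countable division ring of characteristic zero which is algebraic, two-generated as an algebra, and infinite-dimensional over its center. Being algebraic, that ring already has no free subalgebra. Its stated properties do not address growth, amenability, or subrings which fail to contain the center. We have not compared the two constructions, and they may have ideas in common. What we claim as new is parts (2) and (3) of Theorem \ref{thm:main}.

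\medskip
\noindent\textbf{(III) Ring theory: Orders and minimal non-commutative rings}\\
Infinite-dimensional division rings are usually built as rings of fractions. This is impossible for $D$: no proper subring generates it as a division ring (Corollary \ref{cor:orders}).

Bavula and Blacher show that an infinite non-commutative ring, all of whose proper subrings and quotients are commutative, is a division ring. They ask whether one exists \cite[Theorem 5.9, Problem 5.10]{BB}. Such a ring would be generated as a ring by two elements, and each of its subrings would be commutative or a division ring. Our ring has both properties once ``commutative'' is relaxed to ``locally PI''. We do not settle their problem. Nor do we treat positive characteristic or uncountable centers.

\medskip
Here is the idea of the proof. We work with quotients $A$ of $\bQ\langle x,y \rangle$, equipped with a map to a division algebra $\Delta$ over a number field, such that the representation schemes of $A$ are smooth at all multiples of the resulting module. We call these \emph{models}. Smoothness lets us pass to division algebras of much larger degree $N$, where the representations have on the order of $N^2$ parameters. Making one suitable element $c$ algebraic uses at most $N$ of them. If $c$ lies in a subring $R$ and its eigenvalues are $p$-adic units, then the new relation puts an integer prime to $p$ into $R$. Doing this for all $p$, with $c$ in prescribed right ideals of $R$, makes $R$ a division ring. The parameters which remain at the end prevent amenability. The steps are as follows:
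$$
\begin{array}{c}
R \subset A \text{ is finitely generated and not PI, and } 0 \neq f \in R \\[2pt]
\Downarrow \ \text{Proposition \ref{prop:growth}} \\[2pt]
\text{the characters of } R \text{ vary in families of quadratic dimension} \\[2pt]
\Downarrow \ \text{Proposition \ref{prop:transverse}} \\[2pt]
\text{some } c \in fR \text{ has independently varying eigenvalues} \\[2pt]
\Downarrow \ \text{Theorem \ref{thm:step}} \\[2pt]
\text{in a new model, } fR \text{ contains an integer prime to } p \\[2pt]
\Downarrow \ \text{Propositions \ref{prop:alternative} and \ref{prop:expansion}} \\[2pt]
\text{in the limit, non-PI subrings of this kind are division rings and satisfy (3).}
\end{array}
$$

\begin{rem}
The principle that relations of large order cost little is borrowed from the torsion groups of positive rank gradient of Schlage-Puchta \cite{SP} and Osin \cite{Osin}, and from those of positive first $L^2$-Betti number of L\"uck and Osin \cite{LO}. Our proof of non-amenability is a linear version of the vanishing of that Betti number for amenable groups \cite{CG}. The arithmetic input is a theorem of Moret-Bailly \cite{MB}.
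\end{rem}

The paper is arranged as follows. In Section \ref{s:models}, we define models and describe their representation schemes. In Section \ref{s:construction}, we state the inductive step, construct $D$, and prove parts (1) and (2) of Theorem \ref{thm:main}. In Section \ref{s:amenability}, we prove part (3). The last two sections establish the inductive step. Section \ref{s:spectra} studies the restriction of a generic representation to a subring, and Section \ref{s:step} chooses and imposes the new relation.

\section{Models and their representation schemes} \label{s:models}

\subsection{Conventions}

Throughout, $F := \bQ\langle x,y\rangle$, and number fields are subfields of $\bC$. We write $\langle S \rangle$ for the subring generated by a set $S$, with no identity adjoined, and $\tr$ for the (reduced) trace.

Let $\St_j$ be the standard polynomial of degree $j$. By the Amitsur--Levitzki theorem, a central simple algebra of degree $s$ satisfies $\St_{2j}$ if and only if $j \geq s$. We say that a ring is PI if it satisfies some $\St_j$. For subrings of a division ring this is the usual notion, by Posner's theorem. See \cite{Row} for these facts, and \cite{Rei} for central simple algebras and maximal orders over local and global fields.

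For a quotient $A$ of $F$, an $A$-\emph{module} is a finite-dimensional module over $A_\bC := A \otimes_\bQ \bC$. Let $\Rep_N(A) \subset \Mat_N(\bC)^2$ be the scheme of $N$-dimensional modules. Its tangent space at $M$ is $\Der(A, \End M)$. For $a \in A$, the function $\tr a$ has differential $\partial \mapsto \tr(\partial a)$.

We will use the following observation twice. The argument goes back to Flanders \cite{Fla}.

\begin{lem} \label{lem:linear}
Let $U,U'$ be finite-dimensional vector spaces over an infinite field. Let $\mathcal{L} \subset \Hom(U,U')$ be a subspace with $\mathcal{L}u = U'$ for all nonzero $u \in U$. Then some member of $\mathcal{L}$ is injective or surjective.
\end{lem}

\begin{proof}
Take $\varphi \in \mathcal{L}$ of maximal rank. If it is neither injective nor surjective, there are $u \in \ker \varphi$ and $\psi \in \mathcal{L}$ with $\psi(u) \notin \varphi(U)$. Then $\varphi + t\psi$ has larger rank for all but finitely many scalars $t$.
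\end{proof}

\subsection{Formal neighborhoods}

Let $V$ be a simple $A$-module of dimension $n$, with annihilator $\fm \subset A_\bC$. Put $\widehat{A}_V := \varprojlim A_\bC/\fm^j$ and
$$
e := \dim \Ext^1(V,V) = \dim \Der(A,\End V) - n^2+1 .
$$

\begin{defn}
$V$ is \emph{unobstructed} if $\Rep_{nm}(A)$ is smooth at $V^{\oplus m}$ for every $m \geq 1$.
\end{defn}

The next lemma is an elementary case of the descriptions of formal neighborhoods in representation schemes given in \cite[\S 6]{BGV} and \cite[\S 5]{KS}.

\begin{lem} \label{lem:local}
We have $\widehat{A}_V \cong \Mat_n(\ps{w_1,\dots,w_e}/J)$ for a closed ideal $J \subset (w_1,\dots,w_e)^2$. The module $V$ is unobstructed if and only if $J=0$.
\end{lem}

\begin{proof}
Each $A_\bC/\fm^j$ is finite-dimensional, with semisimple quotient $\Mat_n(\bC)$. Lifting matrix units gives $\widehat{A}_V \cong \Mat_n(\Lambda)$, where $\Lambda$ is complete local with residue field $\bC$. Its cotangent space is dual to $\Ext^1(V,V)$. This proves the first claim.

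Let $O$ be a commutative local Artinian $\bC$-algebra with residue field $\bC$. An $O$-point of $\Rep_{nm}(A)$ centered at $V^{\oplus m}$ is a continuous map $\widehat{A}_V \to \Mat_{nm}(O)$. Two systems of matrix units which agree modulo a proper ideal of $O$ are conjugate by a matrix congruent to $1$ modulo that ideal. Once the matrix units are standard, the point is a local map $\Lambda \to \Mat_m(O)$. So the infinitesimal lifting property holds at $V^{\oplus m}$ if and only if it holds for these maps. They form the formal subscheme of $\Mat_m(\bC)^e$ at $0$ cut out by the matrix entries of the elements of $J$. The equations have order at least two, so the subscheme is smooth if and only if they all vanish. Finally, a nonzero series is nonzero on generic $m \times m$ matrices for large $m$.
\end{proof}

The linear term of an element $h \in \fm$ is the map $\Ext^1(V,V) \to \End V$ given by $\partial \mapsto \partial h$. If $V$ is unobstructed and $W = (W_1,\dots,W_e) \in \Mat_m(\bC)^e$, then the substitution $w = tW$ defines a $\bC[\![t]\!]$-point of $\Rep_{nm}(A)$ centered at $V^{\oplus m}$.

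\subsection{Models}

Consider a triple $\cM = (A,\Delta,\rho)$. Here $A$ is a quotient of $F$, $\Delta$ is a central division algebra of degree $n$ over a number field $K$, and $\rho: A \to \Delta$ is a homomorphism whose image spans $\Delta$ over $K$. A splitting of $\Delta \otimes_K \bC$ gives a simple $A$-module $V$ of dimension $n$. For a finite set $S \subset F$, define
\begin{equation} \label{eq:tau}
\tau_S(\cM) := n^{-2} \dim_K \{ (\partial s)_{s \in S} \mid \partial \in \Der(A,\Delta) \}.
\end{equation}

\begin{defn}
The triple $\cM$ is a \emph{model}, of degree $n$, if:
\begin{itemize}
\item[(M1)] $V$ is unobstructed;
\item[(M2)] $\tau_{\{x,y\}}(\cM)>1$, or equivalently $e \geq 2$;
\item[(M3)] $\tr(\partial x) \neq 0$ for some $\partial \in \Der(A,\Delta)$;
\item[(M4)] $A \to \widehat{A}_V$ is injective.
\end{itemize}
A \emph{refinement} of $\cM$ is a model $(A',\Delta',\rho')$ in which $A'$ is a quotient of $A$. No relation between $\rho$ and $\rho'$ is required.
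\end{defn}

\begin{rem} \label{rem:M4}
Condition (M4) can always be arranged by replacing $A$ with its image in $\widehat{A}_V$. This changes neither $\widehat{A}_V$ nor $\Der(A,\Delta)$.
\end{rem}

\begin{exam} \label{ex:initial}
Take $A=F$, $\Delta = \bQ$, and $\rho(x)=\rho(y)=0$. This is a model with $\tau_{\{x,y\}} = 2$.
\end{exam}

Fix a model. For a central simple $K$-algebra $C$ of degree $m$, the maps $A \to \Delta \otimes_K C$ are parametrized by a closed subscheme of the affine $K$-space $(\Delta \otimes_K C)^2$. It is a $K$-form of $\Rep_{nm}(A)$, and $\rho \otimes 1$ is a smooth $K$-point. Let $X_C$ be the reduced irreducible component through this point. It is geometrically irreducible. Let $X_C^\circ \subset X_C$ be the dense open set where the ambient scheme is smooth. For $C = \Mat_m(K)$ we write $X_m$ and $X_m^\circ$. Over any field splitting $C$, a splitting identifies $X_C$ with $X_m$.

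\begin{lem} \label{lem:tower}
\begin{itemize}
\item[(a)] $X_m(\bC)$ is stable under conjugation, and $X_m \oplus X_{m'} \subset X_{m+m'}$.
\item[(b)] A nonzero element of $A$ is not identically zero on $X_m$, for all large $m$.
\item[(c)] The simple modules are dense in $X_m(\bC)$.
\item[(d)] Every simple $M \in X_m^\circ(\bC)$ is unobstructed, and the component through $M^{\oplus k}$ is $X_{mk}$.
\end{itemize}
\end{lem}

\begin{proof}
An irreducible subset of $\Rep_{nm}(A)$ containing $V^{\oplus m}$ lies in $X_m$. This gives (a). Part (b) follows from (M4) by substituting $w=tW$ for general $W$.

For (c), use (M2) to choose $W$ with $W_1,W_2$ generating $\Mat_m(\bC)$. Choose words $u_l$ whose values $u_l(W)$ form a basis. Since $A_\bC$ is dense in $\widehat{A}_V$, it has elements with initial terms $E_{ab} \otimes u_l$. Their values at $w=tW$ form a basis of $\Mat_{nm}(\bC(\!(t)\!))$. So the open condition of absolute simplicity holds somewhere on $X_m$.

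For (d), note that $\Der(A,\End(M^{\oplus k})) \cong \Der(A,\End M)^{k^2}$ for every module $M$. Applied to multiples of $V$, this gives $\dim X_{mk} = k^2 \dim X_m$. Applied to $M \in X_m^\circ(\bC)$, it shows that the tangent space at $M^{\oplus k}$ has this same dimension. Since $M^{\oplus k} \in X_{mk}$, the point is smooth.
\end{proof}

\subsection{Points with values in division algebras}

A \emph{level} is a positive integer $m$ coprime to $n$. For every level there is a central division $K$-algebra $C$ of degree $m$, split at any prescribed finite set of places: take local invariants $\pm 1/m$ at two other finite places. Then $\Delta \otimes_K C$ is a division algebra, since the degrees are coprime. It remains one over the function field $K(X_C)$. Indeed, $X_C$ has a smooth $K$-point, so $K(X_C)$ embeds in an iterated Laurent series field over $K$.

We also need such points over number fields.

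\begin{thm}[Moret-Bailly {\cite[Th\'eor\`eme 1.3]{MB}}] \label{thm:MB}
Let $\cU$ be a smooth, geometrically irreducible, quasi-projective variety over a number field $K$. For each $v$ in a finite set of places, let $\Omega_v \subset \cU(K_v)$ be non-empty and open. Then there are a finite extension $K'/K$, in which all these places split completely, and a point of $\cU(K')$ whose image under every $K$-embedding $K' \to K_v$ lies in $\Omega_v$.
\end{thm}

Recall that the $K_v$-points near a smooth $K_v$-point of an irreducible variety are Zariski dense.

\begin{cor} \label{cor:points}
Let $C$ be a division algebra whose degree is a level, and let $\cU \subset X_C^\circ$ be dense and open. Then in Theorem \ref{thm:MB} one can require $\Delta \otimes_K C \otimes_K K'$ to be a division algebra.
\end{cor}

\begin{proof}
Add to the given places those at which $\Delta \otimes_K C$ ramifies. At each added place take $\Omega_v = \cU(K_v)$, which is non-empty because $\rho \otimes 1$ is a smooth point. Every local index of $\Delta \otimes_K C$ then survives over $K'$. The global index is the least common multiple of the local ones.
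\end{proof}

\section{Construction of the division ring} \label{s:construction}

In this section we build $D$ as a limit of models, and prove parts (1) and (2) of Theorem \ref{thm:main}.

\subsection{The inductive step}

\begin{thm} \label{thm:step}
Let $\cM = (A,\Delta,\rho)$ be a model. Let $S_0 \subset F$ be a finite set generating a non-PI subring $R \subset A$, let $f \in R$ be nonzero, and let $p$ be a prime. Fix a finite set $\Sigma \subset A \setminus \{0\}$, a finite collection $\cS$ of finite subsets of $F$, and $\eta>0$. Then $\cM$ has refinements $\cM'=(A',\Delta',\rho')$ of arbitrarily large degree such that:
\begin{itemize}
\item[(a)] $\rho'(g) \neq 0$ for all $g \in \Sigma$;
\item[(b)] $\tau_S(\cM') > \tau_S(\cM) - \eta$ for all $S \in \cS$, and $\tau_{S_0}(\cM')>1$;
\item[(c)] the image of $fR$ in $A'$ contains an integer prime to $p$.
\end{itemize}
\end{thm}

The proof occupies Sections \ref{s:spectra} and \ref{s:step}. Those sections use only Section \ref{s:models}, so we may assume the theorem until then.

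\subsection{The limit}

A \emph{task} is a triple $(S,f,p)$, where $S \subset F$ is finite, $f \in \langle S \rangle$, and $p$ is prime. It is \emph{active} in a model $(A,\Delta,\rho)$ if the image of $\langle S \rangle$ in $A$ is not PI and the image of $f$ is nonzero. The task $(\{x,y\},x,2)$ is always active, by Lemma \ref{lem:tower}(c) and (M3). Enumerate the tasks, and enumerate $F$ as $g_1,g_2,\dots$.

We construct successive refinements $\cM_i = (A_i,\Delta_i,\rho_i)$, of degrees $n_i>i$, along with:
\begin{itemize}
\item increasing finite sets $\Sigma_i \subset F$, with $\rho_i(g) \neq 0$ for all $g \in \Sigma_i$;
\item increasing finite collections $\cS_i$ of finite subsets of $F$, and constants $\delta_S>0$ independent of $i$, with
\begin{equation} \label{eq:invariant}
\tau_S(\cM_i) > 1+\delta_S \quad \text{for all } S \in \cS_i .
\end{equation}
\end{itemize}
Start with Example \ref{ex:initial} and $\Sigma_0 = \cS_0 = \emptyset$. At step $i$, let $(S,f,p)$ be the $i$th task if it is active in $\cM_{i-1}$, and $(\{x,y\},x,2)$ otherwise. Let $\Sigma$ consist of $\Sigma_{i-1}$, together with $g_i$ if $g_i$ is nonzero in $A_{i-1}$. Apply Theorem \ref{thm:step} to this task, to $\Sigma$, and to $\cS_{i-1}$, with $\eta$ small enough to preserve the finitely many inequalities \eqref{eq:invariant}. This gives $\cM_i$. Put $\cS_i := \cS_{i-1} \cup \{S\}$. If $S$ is new, use $\tau_S(\cM_i)>1$ to choose $\delta_S$. Finally, $\rho_i(\langle x,y \rangle)$ spans $\Delta_i$ and $n_i>i$, so some value of $\St_{2i}$ on $\langle x,y\rangle$ is not killed by $\rho_i$. Add one such value to $\Sigma$ to form $\Sigma_i$.

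\begin{defn}
$D := \varinjlim A_i$.
\end{defn}

An element of $F$ which is zero in $D$ is zero in $A_i$ for all large $i$. An element which is nonzero in $D$ lies in $\Sigma_i$ for all large $i$, and so has nonzero image in $\Delta_i$. Hence $D$ is a domain containing $\bQ$.

\subsection{Subrings and the center}

\begin{prop} \label{prop:alternative}
Every subring of $D$ is locally PI or a division ring. Moreover, $D = \langle x,y \rangle$, and $D$ is a division ring which is not PI.
\end{prop}

\begin{proof}
Let $R \subset D$ be finitely generated and not PI, and let $f \in R$ be nonzero. Lift the generators to a finite set $S \subset F$, and lift $f$ to $\langle S \rangle$. For every prime $p$, the task $(S,f,p)$ is active in every $\cM_i$, so it is carried out. Thus the additive group $fR \cap \bZ$ is not contained in any $p\bZ$, and $1 \in fR$. So $R$ contains $1$, and each of its nonzero elements has a right inverse in $R$. Hence $R$ is a division ring.

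A subring which is not locally PI is a directed union of such rings $R$, so it too is a division ring. By the choice of $\Sigma_i$, the subring $\langle x,y \rangle \subset D$ satisfies no $\St_{2i}$. Hence it is a division ring. It therefore contains $\bQ$, and equals $D$.
\end{proof}

\begin{prop} \label{prop:center}
The center $Z$ of $D$ is algebraic over $\bQ$, and $x$ is transcendental over $Z$.
\end{prop}

\begin{proof}
Let $z \in F$ be central in $D$. For large $i$ it commutes with $x$ and $y$ in $A_i$, so it is central in the completion $\Mat_{n_i}(\ps{w_1,\dots,w_e})$. Since $e \geq 2$, the center of this algebra is $\bC$. So the image of $z$ there is the algebraic number $\rho_i(z)$. By (M4), $z$ is algebraic over $\bQ$ in $A_i$, and hence in $D$.

If $x$ were algebraic over $Z$, it would be algebraic over $\bQ$ in some $A_i$. Then $\tr x$ would take finitely many values on the variety $X_1$ of $\cM_i$, contrary to (M3).
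\end{proof}

\begin{cor} \label{cor:orders}
No proper subring generates $D$ as a division ring. In particular, $D$ is not the quotient ring of a proper Ore subring, and it has no non-trivial valuation.
\end{cor}

\begin{proof}
Suppose that $R$ generates $D$ as a division ring. So does some finitely generated subring of $R$, since $x$ and $y$ are rational expressions in finitely many elements. If this subring were PI, then $D$ would be PI by Posner's theorem. So $R$ is not locally PI. Hence it is a division ring, and $R=D$.
\end{proof}

\section{The isoperimetric inequality} \label{s:amenability}

We now prove part (3) of Theorem \ref{thm:main}. The point is that an almost invariant subspace of $D$ would tile $\Delta_i$. Every derivation would then be almost inner, which \eqref{eq:invariant} forbids.

\begin{prop} \label{prop:expansion}
Let $S \subset F$ be a finite set generating a non-PI subring of $D$. Then $S \in \cS_i$ for large $i$, and
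$$
\dim_Z(U+SU) \geq \left(1+ \frac{\delta_S}{|S|^2}\right) \dim_Z U
$$
for every finite-dimensional $Z$-subspace $U \subset D$.
\end{prop}

\begin{proof}
Some task with first entry $S$ is always active, so $S \in \cS_i$ for large $i$. Assume $U \neq 0$, and put $U_0 := \{u \in U \mid Su \subset U\}$. Let $\omega$ and $\omega_0$ be the dimensions of $U$ and $U_0$. Since $U_0$ is the kernel of the natural map $U \to ((U+SU)/U)^S$, it suffices to show
\begin{equation} \label{eq:folner}
\delta_S \leq |S| \, (1-\omega_0/\omega).
\end{equation}

Choose a basis $b_1,\dots,b_\omega$ of $U$ whose first $\omega_0$ members span $U_0$. Then
\begin{equation} \label{eq:table}
s b_j = \sum_l z_{sjl} \, b_l \qquad (s \in S, \ j \leq \omega_0),
\end{equation}
with $z_{sjl} \in Z$. Now $D$ is a simple $D \otimes_Z D^{\op}$-module with endomorphism ring $Z$. By the density theorem there are operators $\phi_j$, each of the form $u \mapsto \sum_r a_r u a_r'$, with $\phi_j(b_j)=1$ and $\phi_j(b_l)=0$ for $l \neq j$. Lift all of these elements to $F$. For large $i$, the equations for the $\phi_j$, the equations \eqref{eq:table}, and the equations $[z_{sjl},x]=[z_{sjl},y]=0$ hold in $A_i$.

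Fix such an $i$. Write $\Delta = \Delta_i$, let $K$ be its center, and put $\nu := \dim_K \Delta = n_i^2$. In $\Delta$, the $z_{sjl}$ lie in $K$, and the operators $\phi_j$ show that the $b_j$ are linearly independent over $K$. Let $U_K$ be their span, and put $k := \lfloor \nu/\omega \rfloor$. Because $\Delta$ is a division algebra, Lemma \ref{lem:linear} applies to the maps
$$
U_K^k \to \Delta, \qquad (u_1,\dots,u_k) \mapsto \sum_r u_r v_r \qquad (v_1,\dots,v_k \in \Delta).
$$
Since $k\omega \leq \nu$, we can choose the $v_r$ so that the $k\omega$ elements $b_j v_r$ are linearly independent.

Let $A_i$ act on the vector space $\Delta$ by left multiplication. As a $\Delta$-bimodule, $\End_K \Delta \cong \Delta \otimes_K \Delta^{\op}$ is a sum of $\nu$ copies of $\Delta$. So the tuples $(\partial s)_{s \in S}$, for $\partial \in \Der(A_i, \End_K \Delta)$, form a space of dimension $\tau_S(\cM_i) \nu^2$. Each $z_{sjl}$ is central in $A_i$ and acts as a scalar. Hence $\partial z_{sjl}$ lies in the centralizer of $\Delta$, which has dimension $\nu$. The derivations killing all the $z_{sjl}$ therefore have codimension at most $|S|\omega^2 \nu$.

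Given such a derivation, choose $\varphi \in \End_K \Delta$ with $\varphi(b_j v_r) = (\partial b_j) v_r$ for all $j,r$. For $s \in S$ and $j \leq \omega_0$, equation \eqref{eq:table} gives
$$
(\partial s)(b_j v_r) = \partial(s b_j) v_r - s (\partial b_j) v_r = \varphi(s b_j v_r) - s \varphi(b_j v_r).
$$
So $\partial s - [\varphi,s]$ vanishes on a subspace of dimension $k\omega_0$ which does not depend on $\partial$. Counting the choices for $\varphi$ and for these differences, we obtain
$$
(1+\delta_S)\nu^2 - |S|\omega^2\nu \leq \nu^2 + |S| \, \nu \, (\nu - k\omega_0).
$$
Dividing by $\nu^2$ and letting $i \to \infty$ gives \eqref{eq:folner}.
\end{proof}

\begin{cor} \label{cor:amenable}
A nonzero $Z$-subalgebra of $D$ is amenable if and only if it is locally PI. A finitely generated one has either polynomial or exponential growth. In particular, $D$ is non-amenable and has exponential growth.
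\end{cor}

\begin{proof}
Finitely generated PI algebras have polynomial growth \cite{Ber}, so locally PI algebras are amenable. Any other subalgebra contains a set $S$ as in Proposition \ref{prop:expansion}, and so is not amenable. Iterating the inequality gives exponential growth.
\end{proof}

\section{Variation of spectra on a subring} \label{s:spectra}

For the rest of the paper, fix $\cM$, $S_0$, $R$, $f$, and $p$ as in Theorem \ref{thm:step}. The aim of this section is to find an element of $fR$ whose eigenvalues vary independently on $X_m$. The difficulty is that a generic module may be reducible over $R$, and may have multiplicities.

\subsection{The generic restriction}

Let $m$ be a level and $C$ a central division $K$-algebra of degree $m$. Put $\bK := K(X_C)$ and $\bD := \Delta \otimes_K C \otimes_K \bK$, and let $\xi: A \to \bD$ be the generic point. Recall that $\bD$ is a division algebra. So the $\bK$-subalgebra $B$ generated by $\xi(R)$ is a division algebra; call its center $E$. Define
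$$
s_m := \deg B, \qquad d_m := s_m [E:\bK], \qquad \mu_m := nm/d_m ,
$$
and let $t_m$ be the transcendence degree of the field generated by the functions $\tr c$, for $c \in R$. Equivalently, $t_m$ is the generic rank of their differentials.

Call $M \in X_m(\bC)$ \emph{generic} if it lies in no proper subvariety defined over $\overline{\bQ}$. Since $\bD$ is free over $B$, the restriction of a generic module to $R$ is a sum of $[E:\bK]$ non-isomorphic simple modules of dimension $s_m$, each with multiplicity $\mu_m$. In particular, these numbers do not depend on $C$. For every $j$, some value of $\St_{2j}$ on $R$ is nonzero in $A$. So Lemma \ref{lem:tower}(b) gives
\begin{equation} \label{eq:s}
s_m \to \infty \quad \text{as } m \to \infty.
\end{equation}

For $c \in R$, there is a monic polynomial $\chi_c$ of degree $d_m$, with coefficients depending on the point of $X_m$, such that
\begin{equation} \label{eq:chi}
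\det(t-c) = \chi_c(t)^{\mu_m} \qquad \text{and} \qquad \chi_c(c) = 0 .
\end{equation}
At a generic point, $\chi_c$ is the product of the characteristic polynomials of $c$ on the distinct simple constituents. By Newton's identities, its coefficients generate the same $\bQ$-algebra as $\tr c, \dots, \tr c^{d_m}$. They are therefore regular functions, and \eqref{eq:chi} holds on all of $X_m$.

\subsection{Quadratic growth of characters}

\begin{prop} \label{prop:growth}
There is a level $m_0$ such that $t_{m_0k} \geq k^2$ for every level $k$.
\end{prop}

\begin{proof}
If every $\tr c$, for $c \in R$, is constant on $X_m$, then the constituents of a generic module are composition factors of $V|_R$, and $s_m \leq n$. So by \eqref{eq:s} there are a level $m_1$ and $c \in R$ with $\tr c$ non-constant on $X_{m_1}$. At a generic point of $X_{m_1}$, some eigenvalue of $c$ is then transcendental over $\bQ$. The eigenvalues are conjugate over $\bK$, so all of them are.

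Choose a level $l$ with $s := s_{m_1l} > nm_1$, and put $m_0 := m_1l$. Let $M \in X_{m_0}(\bC)$ be generic. We claim that, on some simple constituent of $M|_R$, the element $c$ has two algebraically independent eigenvalues.

Suppose not. Then the characteristic polynomials of $c$ on the constituents lie in a closed subvariety $\Gamma$ of the space of monic polynomials of degree $s$, which is defined over $\overline{\bQ}$ and has dimension at most one. Multiplication of monic polynomials is a finite morphism. So the products of $nm_0/s$ members of $\Gamma$ form a closed set, and it contains $\det(t-c)$ at every point of $X_{m_0}$. Consider the point $M_1 \oplus \dots \oplus M_l$, where the $M_i$ are algebraically independent generic points of $X_{m_1}$. As $s>nm_1$, a factor of degree $s$ has roots from two different summands. These roots are algebraically independent, so the factor is not in $\Gamma$. This proves the claim.

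Near $M$ we can write $c = \sum_j \lambda_j \pi_j$, with distinct holomorphic eigenvalues $\lambda_j$ and holomorphic projectors $\pi_j$, because $\xi(c)$ has a separable minimal polynomial. Let $\lambda_1,\lambda_2$ be the eigenvalues of the claim. They are algebraically independent algebraic functions and $M$ is generic, so $d\lambda_1,d\lambda_2$ are linearly independent at $M$. By Lemma \ref{lem:tower}, $M$ is simple and unobstructed. Choose the coordinates of Lemma \ref{lem:local} at $M$ with $w_1,w_2$ corresponding to $d\lambda_1,d\lambda_2$.

For $i=1,2$, take $q_i \in \bC[t]$ vanishing at every $\lambda_j(M)$, with derivative $1$ at $\lambda_i(M)$ and $0$ at the others. Then $q_i(c)$ has initial term $\pi_i \otimes w_i$ in $\widehat{A}_M$. The image of $\bC + \bC R$ in $\End M$ is semisimple. Let $\epsilon$ be its central idempotent belonging to the constituent of the claim. Since $\epsilon \pi_i \neq 0$, the two-sided ideal generated by $\pi_i$ contains $\epsilon$. So there are $h_1,h_2 \in \bC + \bC R$ with initial terms $\epsilon \otimes w_1$ and $\epsilon \otimes w_2$.

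Substituting generic $k \times k$ matrices for the $w_j$ gives a formal family in $X_{m_0k}$. On it, the trace of a word in $h_1,h_2$ has initial form $\operatorname{rank}(\epsilon)$ times the trace of the same word in $w_1,w_2$. The traces of words in two generic $k \times k$ matrices have transcendence degree $k^2+1$. Series with algebraically independent initial forms are algebraically independent, and the result follows.
\end{proof}

\begin{cor} \label{cor:rank}
Put $\delta_0 := \frac{1}{2}(nm_0)^{-2}$. For every sufficiently large level $m$ divisible by $m_0$,
$$
\dim_\bK \{ (\partial s)_{s \in S_0} \mid \partial \in \Der(A,\bD) \} \geq (1+\delta_0)(nm)^2 .
$$
\end{cor}

\begin{proof}
Put $N := nm$. The centralizer of $B$ in $\bD$ has dimension $N^2/\dim_\bK B \leq N^2/s_m^2$. So the inner derivations contribute at least $N^2(1-s_m^{-2})$. The differentials $d \tr c$, for $c \in R$, are linear forms on the displayed space which vanish on inner derivations. Their rank is $t_m \geq 2\delta_0N^2$. Now use \eqref{eq:s}.
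\end{proof}

\subsection{Transverse elements}

\begin{defn}
Let $m$ be a level. An element $c \in R$ is \emph{transverse} at a point of $X_m^\circ$ if the differentials of
$$
\tr x, \ \tr c, \ \tr c^2, \ \dots, \ \tr c^{d_m}
$$
are linearly independent there.
\end{defn}

This condition is Zariski open in the point. If $c$ is a linear combination of fixed elements, it is also Zariski open in the coefficients.

\begin{prop} \label{prop:transverse}
For every sufficiently large level $m$ divisible by $m_0$, some $c \in fR$ is transverse at the generic point of $X_m$.
\end{prop}

\begin{proof}
Write $d := d_m$. For large $m$ we have $\xi(f) \neq 0$, and $t_m > nm \geq d$ by Proposition \ref{prop:growth}. By (M3) and Lemma \ref{lem:tower}(a), $\tr x$ is not constant on $X_m$. So
$$
T := \{\partial \in \Der(A,\bD) \mid \tr(\partial x) = 0\}
$$
is a hyperplane, and we need $d\tr c,\dots,d\tr c^d$ to be independent on $T$.

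Let $\cR$ be the $\bK$-span of $1$ and $R$ in $\bK \otimes_\bQ A$. Extend $\xi$ and all derivations $\bK$-linearly, and let $\fn$ be the kernel of $\xi: \cR \to B$. We first check that $\partial(\fn) \subset B$. A tangent vector at the generic point has the form $a \mapsto \vartheta(\xi(a))$, for a $K$-derivation $\vartheta$ of $\bK$ acting on the last factor of $\bD$. If $h = \sum_i \alpha_i a_i \in \fn$, with $\alpha_i \in \bK$ and $a_i \in R \cup \{1\}$, then
$$
0 = \vartheta\Big(\sum_i \alpha_i \xi(a_i)\Big) = \sum_i \vartheta(\alpha_i)\xi(a_i) + \partial h,
$$
so $\partial h \in B$. Thus $\partial|_\fn$ lies in the $E$-vector space $H$ of $\cR$-bimodule maps $\fn \to B$.

Let $\overline{T} \subset H$ be the image of $T$. A derivation killing $\fn$ descends to a $\bK$-linear derivation $B \to \bD$. This is inner, since $B$ is separable, so every $d \tr c$ with $c \in R$ vanishes on it. Hence
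$$
\dim_\bK \overline{T} \geq t_m - 1 \geq d .
$$
Choose a maximal subfield $L = \bK(\theta)$ of $B$. It contains $E$ and has degree $d$ over $\bK$. Apply Lemma \ref{lem:linear} to the restrictions to $\overline{T}$ of the $E$-linear maps $E\overline{T} \to L$. We obtain an $E$-linear map $\psi: E\overline{T} \to L$ with $\psi(\overline{T}) = L$.

The bimodule $B$ is simple, with endomorphism ring $E$. So any $E$-basis $\varphi_1,\dots,\varphi_r$ of $E\overline{T}$ defines a surjection $\fn \to B^r$. It follows that there is $h \in \fn$ with $\varphi(h) = \psi(\varphi)$ for all $\varphi \in E\overline{T}$. Thus $\partial \mapsto \partial h$ maps $T$ onto $L$. The trace form of $L$ is non-degenerate, so the $d$ forms
\begin{equation} \label{eq:forms}
\partial \mapsto \tr(\theta^{j-1}\partial h), \qquad 1 \leq j \leq d,
\end{equation}
are independent on $T$.

Choose $c_0,g \in \cR$ with $\xi(c_0) = \theta$ and $\xi(f^2g)=1$. Multiplying $c_0$ and $h$ on the left by $f^2g$ changes neither $\xi(c_0)$ nor any $\partial h$. So we may assume that both lie in the $\bK$-span of $fR$. For $c = c_0+\alpha h$, with $\alpha \in \bK$, the forms $\partial \mapsto \tr(\xi(c)^{j-1}\partial c)$ are affine in $\alpha$, with leading coefficients \eqref{eq:forms}. They are therefore independent on $T$ for all but finitely many $\alpha$. Write such a $c$ as a $\bK$-linear combination of elements of $fR$. Independence is an open condition on the coefficients, so it also holds for some integer coefficients. For the resulting $c \in fR$, the forms are $j^{-1} d\tr c^j$.
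\end{proof}

\begin{cor} \label{cor:stable}
There is a level $m_2$, divisible by $m_0$, such that every level $m$ divisible by $m_2$ satisfies the conclusions of Corollary \ref{cor:rank} and Proposition \ref{prop:transverse}, and has $\mu_m = \mu_{m_2}$.
\end{cor}

\begin{proof}
Among the levels divisible by $m_0$ and beyond the bounds in those two results, choose $m_2$ with $\mu_{m_2}$ minimal. Then $\mu_{m_2k} \geq \mu_{m_2}$ for all levels $k$. If $c$ is generically transverse on $X_{m_2}$, then $\chi_c: X_{m_2} \to \bA^{d_{m_2}}$ is dominant. So $c$ has $kd_{m_2}$ distinct eigenvalues on a suitable direct sum of $k$ points of $X_{m_2}$. By \eqref{eq:chi}, $d_{m_2k} \geq kd_{m_2}$, which is the opposite inequality.
\end{proof}

\section{The inductive step} \label{s:step}

In this section we prove Theorem \ref{thm:step}. We first show that a transverse element can be made algebraic without losing smoothness. We then find a point at which its eigenvalues can be chosen $p$-adically. Write $\mu := \mu_{m_2}$.

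\subsection{Imposing an algebraic relation}

When $\mu>1$, the equations which make $c$ algebraic are redundant. The following lemma removes the redundancy.

\begin{lem} \label{lem:scalar}
Let $Y \in \Mat_\mu(\ps{w_1,\dots,w_e})$ equal $w_1 \cdot 1$ modulo terms of degree at least two. Suppose that, for infinitely many $k$ and all $W \in \Mat_k(\bC)^e$, the minimal polynomial of $Y(tW)$ over $\bC(\!(t)\!)$ has degree at most $k$. Then $Y$ is conjugate to $z \cdot 1$, for a series $z$ with initial term $w_1$.
\end{lem}

\begin{proof}
Suppose that $Y = z \cdot 1 + H$ modulo terms of degree greater than $j$, where $z$ has initial term $w_1$, and $H$ is a $\mu \times \mu$ matrix of homogeneous polynomials of degree $j \geq 2$. We may assume that the diagonal entries of $H$ sum to zero. We will show that $H = [w_1,G]$, with $G$ homogeneous of degree $j-1$. Conjugation by $1+G$ then removes $H$, and the lemma follows by induction on $j$.

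Take $k$ as in the hypothesis, and $W$ with $W_1$ diagonal with distinct entries. The matrix $t^{-1}z(tW) = W_1+O(t)$ can be diagonalized by a matrix $1+O(t)$. Let $\lambda_a(t)$ be its eigenvalues. A further conjugation by a matrix $1+O(t^{j-1})$ makes $t^{-1}Y(tW)$ block diagonal, with $\mu \times \mu$ blocks
$$
\lambda_a(t) + t^{j-1}H(W)_{aa} + O(t^j), \qquad 1 \leq a \leq k .
$$
Here $H(W)_{aa}$ is formed by taking the $(a,a)$ entry of the value of each entry of $H$. The $k$ blocks have disjoint spectra, so the hypothesis forces each to be scalar. Thus $H(W)_{aa}$ is scalar and traceless, hence zero. By continuity, and by padding with zeros, each entry $h$ of $H$ has the following property for matrices of every size:
\begin{equation} \label{eq:diagonal}
h(W) \text{ has zero diagonal whenever } W_1 \text{ is diagonal.}
\end{equation}

Commutators $[w_1,g]$ also satisfy \eqref{eq:diagonal}. Subtracting such commutators, we may assume that $h$ is a combination of $w_1^j$ and of monomials
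$$
w_1^{a_0} w_{i_1} w_1^{a_1} w_{i_2} \cdots w_1^{a_{l-1}} w_{i_l}, \qquad l \geq 1, \quad i_1,\dots,i_l \neq 1 .
$$
We must show that $h=0$. Setting $W_i=0$ for $i \neq 1$ excludes $w_1^j$. Fix a sequence $(i_1,\dots,i_l)$. With indices in $\bZ/l$ and scalar parameters $\beta_b,\gamma_b$, put
$$
W_1 = \diag(\beta_0,\dots,\beta_{l-1}), \qquad W_i = \sum_{b \,:\, i_b=i} \gamma_b E_{b-1,b} \quad (i \neq 1).
$$
In $h(W)_{00}$, the coefficient of $\gamma_1 \cdots \gamma_l \, \beta_0^{a_0} \cdots \beta_{l-1}^{a_{l-1}}$ is the coefficient of the displayed monomial in $h$. By \eqref{eq:diagonal}, it vanishes.
\end{proof}

\begin{prop} \label{prop:cut}
Let $m$ be a level divisible by $m_2$, and let $M \in X_m^\circ(\bC)$ be simple. Let $c \in R$ be transverse at $M$, and let $q \in \bQ[t]$ be squarefree with $q(c)M=0$. Put $A' := A/(q(c))$. Then $M$ is unobstructed as an $A'$-module. Moreover, $\Der(A',\End M)$ is the common kernel of $d\tr c,\dots,d\tr c^{d_m}$ in $\Der(A,\End M)$.
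\end{prop}

\begin{proof}
Write $N := nm$ and $d := d_m$. By transversality, $1,c,\dots,c^{d-1}$ are linearly independent on $M$. So the minimal polynomial of $c$ on $M$ is $\chi_c$, and it divides $q$. Thus $c$ acts semisimply, with $d$ eigenvalues $\lambda_1,\dots,\lambda_d$, each of multiplicity $\mu$.

By Lemmas \ref{lem:local} and \ref{lem:tower}(d), $\widehat{A}_M = \Mat_N(\Lambda)$ for a free power series algebra $\Lambda$. Removing off-diagonal blocks one degree at a time, we can conjugate $c$ to
$$
\diag(\lambda_1+Y_1,\dots,\lambda_d+Y_d),
$$
where $Y_i \in \Mat_\mu(\Lambda)$ has no constant term. Let $k$ be a level. For $k \times k$ matrices $W$, the substitution $w=tW$ gives a point of $X_{mk}$, and $d_{mk} = kd$ by Corollary \ref{cor:stable}. The blocks have disjoint spectra, so \eqref{eq:chi} gives
\begin{equation} \label{eq:degrees}
\sum_{i=1}^d \deg Y_i(tW) \leq kd ,
\end{equation}
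where $\deg$ denotes the degree of the minimal polynomial over $\bC(\!(t)\!)$.

For $k=1$ this says that each $Y_i(tW)$ is scalar. So the linear part of $Y_i$ is $l_i \cdot 1$, for a linear form $l_i$. Since $d\tr c^j = j\mu \sum_i \lambda_i^{j-1} l_i$, the $l_i$ are independent and have the same span as these differentials. Choose coordinates with $l_i=w_i$.

If each of $W_1,\dots,W_d$ has $k$ distinct eigenvalues, then every term of \eqref{eq:degrees} is at least $k$, and hence equal to $k$. Such tuples are dense, so $\deg Y_i(tW) \leq k$ for all $W$. By Lemma \ref{lem:scalar}, we may assume that $Y_i = z_i \cdot 1$, where $z_i$ has initial term $w_i$.

As $q$ is squarefree, $q(\lambda_i+z_i)$ is $z_i$ times a unit. So the completion of $A'$ at $M$ is the matrix algebra over the quotient of $\Lambda$ by the closed ideal $(z_1,\dots,z_d)$. The $z_i$ are part of a system of free generators of $\Lambda$, so the quotient is a free power series algebra. Both assertions follow, using Lemma \ref{lem:local}.
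\end{proof}

\subsection{Unbounded \texorpdfstring{$p$}{p}-adic points}

To choose the eigenvalues of $c$, we need the image of $R$ to be $p$-adically dense.

\begin{lem} \label{lem:dense}
Let $B_0$ be a finite-dimensional division algebra over $\bQ$, and let $R_0$ be a subring with $\bQ R_0 = B_0$. Suppose that some $c \in R_0$ has an eigenvalue of absolute value greater than one on every simple $B_0 \otimes_\bQ \overline{\bQ}_p$-module. Then $R_0$ is dense in $B_0 \otimes_\bQ \bQ_p$.
\end{lem}

\begin{proof}
Write $B_0 \otimes_\bQ \bQ_p = \prod_j B_j$, with $B_j$ simple, and choose maximal orders $O_j \subset B_j$. The closure of $R_0$ is a subring and a $\bZ_p$-submodule, and it contains a basis. So it contains every $p^aO_j$, for some $a$. It therefore contains the two-sided fractional ideals $p^{2a}O_jc^iO_j$ for all $i \geq 1$. The powers of $c$ are unbounded in $B_j$, and the nonzero two-sided fractional ideals of $O_j$ are the integer powers of its radical. So these ideals exhaust $B_j$.
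\end{proof}

Points with large eigenvalues exist over extensions of $K_v$. Passing to such an extension could split $\Delta$, so we use restriction of scalars instead. Fix $c_1 \in R$ which is generically transverse on $X_{m_2}$.

\begin{lem} \label{lem:far}
There are arbitrarily large levels $m$, divisible by $m_2$, with the following property. For each place $v \mid p$ of $K$, there is a point of $X_m^\circ(K_v)$ at which all but at most $nm_2$ eigenvalues of $c_1$, counted with multiplicity, have absolute value greater than one.
\end{lem}

\begin{proof}
The map $\chi_{c_1}: X_{m_2} \to \bA^{d_{m_2}}$ is dominant, and the polynomials over $\overline{K}_v$ whose roots all have absolute value greater than one are Zariski dense. So, over some finite extension $L_v/K_v$, there is a point of $X_{m_2}^\circ$ at which every eigenvalue of $c_1$ has absolute value greater than one. After enlarging the $L_v$, we may assume that they all have the same degree $\ell$, that $n$ divides $\ell$, and that $\ell$ is as large as we wish. Then $m := m_2(1+\ell)$ is a level.

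The regular representation $L_v \to \Mat_\ell(K_v)$ and direct sum define a morphism from
$$
P_v := (X_{m_2}^\circ)_{K_v} \times \Res_{L_v/K_v} \big( (X_{m_2}^\circ)_{L_v} \big)
$$
to the scheme of maps $A \to \Mat_m(\Delta \otimes_K K_v)$. The variety $P_v$ is smooth and geometrically irreducible, and its image contains $\rho \otimes 1$. So the image lies in $X_m$, and a dense open subset of $P_v$ maps to $X_m^\circ$. The points of $P_v(K_v)$ at which $c_1$ has only eigenvalues of absolute value greater than one on the second summand form a non-empty open set. This set is Zariski dense, so one of its points maps to $X_m^\circ$. The first summand has dimension $nm_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:step}}

\begin{proof}
Enlarge $\Sigma$ so that it contains $f$ and a nonzero value of $\St_{2nm_2}$ on $R$. Enlarge $\cS$ so that it contains $\{x,y\}$, and assume that $\eta < \tau_{\{x,y\}}(\cM)-1$. Take a large level $m$ as in Lemma \ref{lem:far}, with $N := nm$ satisfying $1/N < \min(\eta,\delta_0)$. Let $C$ be a central division $K$-algebra of degree $m$, split at all places above $p$. Choose $c_2 \in fR$ which is generically transverse on $X_m$.

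Let $\cU \subset X_C^\circ$ be the set of points at which:
\begin{itemize}
\item[(i)] the module is absolutely simple, and no element of $\Sigma$ vanishes;
\item[(ii)] for each $S \in \cS$, the map $\partial \mapsto (\partial s)_{s \in S}$ on the tangent space has rank at least $\tau_S(\cM)N^2$;
\item[(iii)] the corresponding map for $S_0$ has rank at least $(1+\delta_0)N^2$;
\item[(iv)] $c_2$ is transverse.
\end{itemize}
All four conditions are open and defined over $K$. Condition (i) holds generically by Lemma \ref{lem:tower}, since $m$ is large. Condition (ii) holds at $\rho \otimes 1$, and (iii) holds generically by Corollary \ref{cor:rank}. So $\cU$ is dense.

For $v \mid p$, let $\Omega_v \subset \cU(K_v)$ consist of the points with the eigenvalue property of Lemma \ref{lem:far}. It is open, by continuity of roots. It is non-empty, because $X_C \cong X_m$ over $K_v$ and the point given by that lemma is smooth. Corollary \ref{cor:points} now gives a number field $K'$, a division algebra $\Delta' = \Delta \otimes_K C \otimes_K K'$ of degree $N$, and a point $\rho': A \to \Delta'$ of $\cU$ which lies in $\Omega_v$ at every place above $v$.

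Put $B_0 := \bQ\rho'(R)$. It is a nonzero finite-dimensional subalgebra of $\Delta'$, hence a division algebra. It does not satisfy $\St_{2nm_2}$, so every simple $B_0 \otimes_\bQ \overline{\bQ}_p$-module has dimension greater than $nm_2$. The map $B_0 \otimes_\bQ \overline{\bQ}_p \to \Delta' \otimes_\bQ \overline{\bQ}_p$ is injective. So each of these modules is a constituent of the $N$-dimensional representation given by some embedding $K' \to \overline{\bQ}_p$. By the choice of $\Omega_v$, the element $c_1$ has an eigenvalue of absolute value greater than one on it. Lemma \ref{lem:dense} shows that $\rho'(R)$ is dense in $B_0 \otimes_\bQ \bQ_p$. Since $\rho'(f)$ is invertible in $B_0$, the set $\rho'(fR)$ is dense as well.

Choose $c_3 \in fR$ with $\rho'(c_3)$ so close to $1$ that all its eigenvalues on $B_0 \otimes_\bQ \overline{\bQ}_p$ are units. For large $a$, the same holds for every element
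$$
c = (1+p^ai)\,c_3 + p^aj\,c_2, \qquad i,j \in \bZ .
$$
These pairs of coefficients are Zariski dense in the plane, and $c_2$ is transverse at $\rho'$. So one such $c \in fR$ is transverse at $\rho'$. Let $q$ be the minimal polynomial of $\rho'(c)$ over $\bQ$, scaled so that $q(0)=1$. Its roots are $p$-adic units, so $uq \in \bZ[t]$ for some integer $u$ prime to $p$. In $A' := A/(q(c))$ we have
$$
u = u - uq(c) \in c\,\bZ[c] \subset fR .
$$

It remains to check that $\cM' := (A',\Delta',\rho')$ has the required properties. By (i), the image of $\rho'$ spans $\Delta'$, and (a) holds. We have just proved (c). Proposition \ref{prop:cut} gives (M1). Together with transversality, it also gives (M3). By the same proposition, $\Der(A',\Delta')$ has codimension $d_m \leq N$ in $\Der(A,\Delta')$. So (ii) and (iii) give
$$
\tau_S(\cM') \geq \tau_S(\cM) - 1/N \quad (S \in \cS), \qquad \tau_{S_0}(\cM') \geq 1+\delta_0-1/N .
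$$
This proves (b) and (M2). Finally, we arrange (M4) by Remark \ref{rem:M4}.
\end{proof}

With Theorem \ref{thm:step} established, Theorem \ref{thm:main} is proved.

\begin{thebibliography}{BGV16}

\bibitem[Bar08]{Bar08}
L.~Bartholdi, \emph{On amenability of group algebras, I}, Israel J. Math. \textbf{168} (2008), 153--165.

\bibitem[Bar19]{Bar19}
L.~Bartholdi, \emph{Amenability of groups is characterized by Myhill's theorem}, with an appendix by D.~Kielak, J. Eur. Math. Soc. \textbf{21} (2019), 3191--3197.

\bibitem[BB26]{BB}
V.~V.~Bavula and N.~Blacher, \emph{On minimal noncommutative rings}, arXiv:2608.09370 (2026).

\bibitem[BR12]{BR}
J.~P.~Bell and D.~Rogalski, \emph{Free subalgebras of quotient rings of Ore extensions}, Algebra Number Theory \textbf{6} (2012), 1349--1367.

\bibitem[Ber82]{Ber}
A.~Berele, \emph{Homogeneous polynomial identities}, Israel J. Math. \textbf{42} (1982), 258--272.

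\bibitem[BGV16]{BGV}
R.~Bocklandt, F.~Galluzzi, and F.~Vaccarino, \emph{The Nori--Hilbert scheme is not smooth for 2-Calabi--Yau algebras}, J. Noncommut. Geom. \textbf{10} (2016), 745--774.

\bibitem[CG86]{CG}
J.~Cheeger and M.~Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986), 189--215.

\bibitem[Ele06]{Elek}
G.~Elek, \emph{The amenability and non-amenability of skew fields}, Proc. Amer. Math. Soc. \textbf{134} (2006), 637--644.

\bibitem[Fla62]{Fla}
H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem[Jat69]{Jat}
A.~V.~Jategaonkar, \emph{Ore domains and free algebras}, Bull. London Math. Soc. \textbf{1} (1969), 45--46.

\bibitem[KS23]{KS}
D.~Kaplan and T.~Schedler, \emph{Multiplicative preprojective algebras are 2-Calabi--Yau}, Algebra Number Theory \textbf{17} (2023), 831--883.

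\bibitem[LO11]{LO}
W.~L\"uck and D.~Osin, \emph{Approximating the first $L^2$-Betti number of residually finite groups}, J. Topol. Anal. \textbf{3} (2011), 153--160.

\bibitem[ML83]{ML83}
L.~Makar-Limanov, \emph{The skew field of fractions of the Weyl algebra contains a free noncommutative subalgebra}, Comm. Algebra \textbf{11} (1983), 2003--2006.

\bibitem[MB89]{MB}
L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem. II}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 181--194.

\bibitem[Ols80]{Ols}
A.~Yu.~Olshanskii, \emph{On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk \textbf{35} (1980), no.~4, 199--200.

\bibitem[OAI26]{OAI}
OpenAI, \emph{A counterexample to Kurosh's division-ring problem}, preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem[Osi11]{Osin}
D.~Osin, \emph{Rank gradient of torsion groups}, Bull. London Math. Soc. \textbf{43} (2011), 10--16.

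\bibitem[Rei75]{Rei}
I.~Reiner, \emph{Maximal Orders}, Academic Press, 1975.

\bibitem[Row80]{Row}
L.~H.~Rowen, \emph{Polynomial Identities in Ring Theory}, Academic Press, 1980.

\bibitem[SP12]{SP}
J.-C.~Schlage-Puchta, \emph{A $p$-group with positive rank gradient}, J. Group Theory \textbf{15} (2012), 261--270.

\bibitem[Smo13]{Smo}
A.~Smoktunowicz, \emph{Golod--Shafarevich algebras, free subalgebras and Noetherian images}, J. Algebra \textbf{381} (2013), 116--130; arXiv:1207.6503.

\end{thebibliography}

\end{document}
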